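\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\IP}{\mathbb P}
\newcommand{\aA}{\mathcal A}
\newcommand{\BB}{\mathcal B}
\newcommand{\CC}{\mathcal C}
\newcommand{\DD}{\mathcal D}
\newcommand{\FF}{\mathcal F}
\newcommand{\HH}{\mathcal H}
\newcommand{\KK}{\mathcal K}
\newcommand{\TT}{\mathcal T}
\newcommand{\VV}{\mathcal V}
\newcommand{\PPPP}{\mathfrak P}
\newcommand{\MM}{\mathsf M}
\newcommand{\xx}{\mathbf x}
\newcommand{\yy}{\mathbf y}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\lag}{\langle}
\newcommand{\rag}{\rangle}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

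\theoremstyle{plain}
\newtheorem*{mt}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Mixing and its breakdown for the two-dimensional Navier--Stokes
system with a random force of infinite energy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Nersesyan proved exponential mixing for the Navier--Stokes system in an
unbounded Poincar\'e domain, or in the plane with Ekman damping, under a
bounded non-degenerate noise of finite energy. We remove the smoothness and
independence assumptions on the coefficients of the noise and obtain a rate
that does not depend on the initial state. In the damped plane we also remove
the finite-energy assumption. The force may tend to zero at infinity
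arbitrarily slowly, or it may consist of infinitely many independent stirrers
of arbitrary strength, provided they are far apart. We then show that the
theorem does not extend to all homogeneous noises. For every viscosity and
damping, we construct a smooth bounded shot noise, invariant in law under all
translations of the plane, for which there are several translation-invariant
stationary measures. They persist under any small additional noise.

\smallskip\noindent
{\bf AMS subject classifications:} 35Q30, 37A25, 60K35, 93B05.

\smallskip\noindent
{\bf Keywords:} Navier--Stokes system, infinite energy, exponential mixing,
homogeneous noise, controllability, Toom's rule.
\end{abstract}

\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

We study the long-time statistics of the Navier--Stokes (NS) system
\begin{equation}\label{NS}
\p_tu-\nu\Delta u+au+\lag u,\nabla\rag u+\nabla p=\eta,\qquad
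\diver u=0,\qquad u|_{\p D}=0
\end{equation}
in an unbounded domain $D\subset\R^2$, with viscosity $\nu>0$ and damping
$a\ge0$. The force is produced by \emph{stirrers} placed at the points of a
non-empty set $Y\subset\R^2$:
\begin{equation}\label{force}
\eta(t,x)=\eta_k(t-k+1,x)\ \text{ for }t\in[k-1,k),\qquad
\eta_k(t,x)=\sum_{y\in Y}\eta_k^y(t,x-y).
\end{equation}
The $\eta_k^y$ are independent random variables with a common law $\ell$ on a
Banach space $E$.

Let $\VV$ be the space of smooth divergence-free fields with compact support
in $D$, and let $\lag x\rag=1+|x|$. For $\gamma\ge0$, let $E^\gamma$ be the
completion of the smooth, compactly supported, divergence-free fields on
$[0,1]\times\R^2$ in the norm
$\sup_{t,x}\lag x\rag^\gamma(|f|+|\nabla f|)$. A set is
\emph{$L$-separated} if its points are at mutual distances at least $L$. We
fix $\gamma\in(2,3)$ and consider three settings.
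\begin{itemize}
\item[(A)] $D$ has smooth boundary and satisfies the Poincar\'e inequality,
$a=0$, $Y=\{0\}$, and $E=L^2([0,1],H)$, where $H$ is the closure of $\VV$ in
$L^2$.
\item[(B)] $D=\R^2$, $a>0$, $Y=\{0\}$, and $E=E^0$.
\item[(C)] $D=\R^2$, $a>0$, $Y$ is any $L$-separated set, and $E=E^\gamma$.
\end{itemize}
In (A), the phase space is $X=H$ with the $L^2$ norm $\|\cdot\|$. In (B) and
(C), $X$ consists of all bounded, uniformly continuous, divergence-free
fields. We then write $\|\cdot\|$ for the sup-norm, but we give $X$ the metric
and the Borel structure of the norm $\int\lag x\rag^{-\gamma}|u|\dd x$. The
only hypothesis on $\ell$ is the following.

\begin{description}
\item[Continuity.] {\sl The support $\KK$ of $\ell$ is compact and contains
zero. The set $F$ of vectors $h\in E$ such that
$\|\ell(\cdot-th)-\ell\|_{\rm var}\to0$ as $t\to0$ is dense in $E$.}
\end{description}

For example, let the vectors $e_j$ span a dense subspace of $E$, let $b_j>0$,
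and let $\sum_jb_j\xi_je_j$ converge uniformly for $|\xi_j|\le1$. Its law
satisfies the hypothesis if the $\xi_j\in[-1,1]$ are independent and have
absolutely continuous laws whose supports contain zero. This is because
translations are continuous in $L^1(\R)$.

The values $u_k=u(k)$ form a Markov chain in $X$. We denote by $\PPPP_k^*$ its
action on measures and by $\|\cdot\|_L^*$ the dual-Lipschitz metric.

\begin{mt}
Let $\ell$ satisfy the continuity hypothesis. In setting {\rm(C)}, assume also
that $L\ge L_0$, where $L_0$ depends only on $\nu,a,\gamma,\ell$. Then, in
each of the three settings, there is exactly one stationary measure $\mu$ on
$X$. Moreover, there is $c>0$ such that
\begin{equation}\label{mix}
\|\PPPP_k^*\lambda-\mu\|_L^*\le C_Re^{-ck},\qquad k\ge0,
\end{equation}
for every $R>0$ and every probability measure $\lambda$ concentrated on
$\{\|u\|\le R\}$.
\end{mt}

The closest earlier result is the Main Theorem of Nersesyan \cite{Ner22}. It
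concerns setting (A), and he notes that the proof also covers finite-energy
forces in the damped plane. His noise is a series as above with $C^1$
densities that are positive at zero, and his rate depends on a compact set
carrying $\lambda$. Case (A) contains that theorem. In case (B), the force may
have infinite energy. In case (C), it need not decay at all: for $Y=L\Z^2$ its
law is periodic in space, and each stirrer may drive the fluid at an
arbitrarily large Reynolds number.

For white noise, polynomial mixing was proved by Nersesyan and Zhao
\cite{NZ24} in the damped plane and by Zhao \cite{Zha26} in a pipe, in answer
to questions of Kuksin and Shirikyan \cite{KS17}. The paper \cite{Zha26}
allows initial states of infinite energy, but in both works the force has
finite energy. For non-compact systems, rates independent of the initial state
were obtained in \cite{LWXZZ24} from an exponential form of asymptotic
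compactness.

One would like to drop the separation condition and cover every bounded,
spatially homogeneous noise. For the Burgers equation, such a theory was
developed in \cite{BCK14,BL19}. For the NS system, uniqueness of a
translation-invariant stationary measure is stated as an open problem in
\cite{Ner22}. We show that it fails in the damped plane. A random object is
called \emph{homogeneous} if its law is invariant under all translations of
$\R^2$.

\begin{theorem}\label{T:non}
Let $D=\R^2$, $\nu,a>0$, and $n\ge2$. There are $\e_0>0$, smooth fields
$f_1,\dots,f_N\in E^\gamma$ with compactly supported curl, and a homogeneous
point process $\xx\subset\R^2$ with marks $c(y)\in\{1,\dots,N\}$, with the
following properties.
\begin{itemize}
\item[\rm1.] The process $\xx$ is $1$-separated, has a finite range of
dependence, and leaves any given ball empty with positive probability.
\item[\rm2.] Let $\xx_k$ be independent copies of $\xx$. Let $\eta_k'$ be any
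i.i.d.\ homogeneous divergence-free fields, independent of the $\xx_k$, with
$|\eta_k'|+|\nabla\eta_k'|\le\e_0$. Then system \eqref{NS} with
\[
\eta_k(t,x)=\sum_{y\in\xx_k}f_{c(y)}(t,x-y)+\eta_k'(t,x)
\]
has at least $n$ linearly independent translation-invariant stationary
measures on $X$.
\end{itemize}
\end{theorem}

There is no deterministic background force here, and $\eta_k'=0$ is allowed.
Since $\eta_k'$ is otherwise arbitrary, the effect is not caused by degeneracy
of the noise, unlike the non-uniqueness found on the torus in \cite{LLS26}.
The same construction shows that the condition $L\ge L_0$ cannot be omitted in
case (C); see Remark~\ref{R:lattice}.

The proof of the Main Theorem follows the controllability method of
\cite{Shi21,KNS20,KZ20,Ner22}. In particular, the splitting of the linearised
flow into a contraction and a compact operator comes from \cite{Ner22}. We use
piecewise constant controls and a coupling that moves the noise only slightly
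even when it fails. The resulting contraction is stable enough to survive the
interaction of infinitely many stirrers. This last step combines the weak
Harris argument of \cite{HMS11} with the Dobrushin--Vasershtein approach to
weakly interacting systems \cite{Vas69}.

For Theorem~\ref{T:non}, we show that a force which does not depend on the
state can imitate a local nonlinear feedback, uniformly over the plane. The
ingredients are the anisotropic kinetic alpha effect of Frisch, She and Sulem
\cite{FSS87}, the generation of commutators by fast oscillations \cite{KJ87},
the large-shift device of Agrachev and Sarychev \cite{AS05}, and register
computations in the spirit of \cite{BC92}. The feedback is a version of Toom's
majority rule \cite{Too80} on a random set that is resampled at each step.
Toom's rule was used to produce phase transitions in coupled map lattices
in \cite{GM00}.

Two limitations should be noted. Our infinite-energy results concern only the
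damped plane. Also, the noise in Theorem~\ref{T:non} is specially designed,
and we prove nothing about homogeneous Gaussian noise.

\subsection*{Notation}

$B(x,R)$ is an open disc, $B(R)=B(0,R)$, and $\psi_y=\psi(\cdot-y)$ for a
function $\psi$ on $\R^2$. We write $v^\perp=(-v_2,v_1)$ and
$\lag u,v\rag=\int u\cdot v\dd x$.

\smallskip\noindent
$C^s$ is the H\"older space of bounded functions on $\R^2$, with norm
$\|\cdot\|_s$; thus $\|\cdot\|_0$ is the sup-norm. For functions of time,
$\|w\|_{s,t}=\sup_{t'\le t}\|w(t')\|_s$.

\smallskip\noindent
$S(u,\eta)$ is the solution of \eqref{NS} at time one with initial state $u$.

\smallskip\noindent
$\|\mu-\mu'\|_L^*$ is the supremum of $|\int g\dd\mu-\int g\dd\mu'|$ over
functions $g$ with $\sup|g|+\operatorname{Lip}g\le1$.

\section{Abstract criterion}

Let $Y$ be at most countable, and let $\BB$ be a complete separable subset of
a vector space with equivalent norms $N_y$, $y\in Y$. We consider the chain
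\[
u_k=S(u_{k-1},\eta_k),\qquad \eta_k=(\eta_k^y)_{y\in Y},
\]
where $S:\BB\times\KK^Y\to\BB$ is measurable and the $\eta_k^y$ are
independent, with a law $\ell$ satisfying the continuity hypothesis. Fix
numbers $a_{yz}\ge0$. For $u,u'\in\BB$ and $\eta,\eta'\in\KK^Y$, put
\begin{gather*}
d_y=N_y(u-u'),\qquad d_y^+=N_y\bigl(S(u,\eta)-S(u',\eta')\bigr),\\
I_y=\sum_{z\ne y}a_{yz}\bigl(d_z+\|\eta^z-\eta'^z\|_E\bigr).
\end{gather*}
In the following conditions, the constants and sets do not depend on $y$.

\medskip
{\bf (i) Regularity.} {\sl There is $C$ such that $d_y\le C$ and
\[
d_y^+\le C(d_y+\|\eta^y-\eta'^y\|_E)+I_y.
\]}

{\bf (ii) Local stabilisation.} {\sl There are $\varkappa<1$, $\delta_0>0$, a
finite set $\HH\subset F$, and a finite Borel partition $\{\KK_i\}$ of $\KK$
with the following property. If $0<d_y<\delta_0$, then for each $i$ there is
$h_{y,i}\in\HH$, depending measurably on $(u,u')$, such that
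\[
d_y^+\le\varkappa d_y+I_y\quad\text{whenever }\eta^y\in\KK_i
\text{ and }\eta'^y=\eta^y+d_yh_{y,i}.
\]}

{\bf (iii$_\delta$) Controllability to zero.} {\sl There are $m\ge1$ and $r>0$
such that $N_y(u_m)<\delta/2$ whenever $u_0\in\BB$ and $\|\eta_k^y\|_E\le r$
for $1\le k\le m$, whatever the other components of the noise are.}

\begin{theorem}\label{T:abs}
Let $s\in(0,1)$, and assume {\rm(i)} and {\rm(ii)}. There is $\delta>0$,
depending only on $s,\ell,C,\varkappa,\delta_0,\HH,\{\KK_i\}$, with the
following property. Suppose that {\rm(iii$_\delta$)} holds and that
$\alpha:=\sup_y\sum_{z\ne y}a_{yz}^s$ is sufficiently small in terms of the
same data and of $m,r$. Then there are $C',c>0$ such that any two trajectories
in $\BB$ can be coupled with
\[
\sup_y\E\min\{1,N_y(u_k-u_k')\}\le C'e^{-ck},\qquad k\ge0.
\]
\end{theorem}

We first construct the coupling of the noises. It resembles a Rokhlin tower.

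\begin{lemma}\label{L:tower}
Let $\lambda\ll\ell$ be a probability measure, let $h\in F$, and let $M\ge2$
be an integer. For all sufficiently small $d>0$, there are random variables
$\xi,\xi'$ with law $\lambda$ such that
\[
\|\xi'-\xi\|_E\le Md\|h\|_E,\qquad \IP\{\xi'\ne\xi+dh\}\le2/M.
\]
Their joint law depends measurably on $d$.
\end{lemma}

\begin{proof}
Let $T$ denote the translation of measures by $dh$. Then
$\|T\lambda-\lambda\|_{\rm var}\to0$ as $d\to0$. This is clear if the density
of $\lambda$ is bounded and Lipschitz, and such functions are dense in
$L^1(\ell)$. Hence, for small $d$, the measure
$\lambda_0=\min_{0\le j<M}T^{-j}\lambda$ has mass at least $1-1/M$. We also
have $\lambda_1:=M^{-1}\sum_{j<M}T^j\lambda_0\le\lambda$. Couple $\lambda_1$
with itself by
\[
\xi=\zeta+jdh,\qquad \xi'=\zeta+((j+1)\bmod M)\,dh,
\]
where $\zeta$ is distributed according to $\lambda_0$ and $j$ is uniform on
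$\{0,\dots,M-1\}$. On the remaining mass $\lambda-\lambda_1$, take $\xi'=\xi$.
All these operations preserve measurability in $d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:abs}]
{\it Step 1: One step of the coupling.} Let $C_1=\max_\HH\|h\|_E$. Since
$s<1$, we can fix $M$ such that
\[
q:=\varkappa^s+2M^{-1}C^s(1+C_1M)^s<1.
\]
Choose $\delta\le\min\{1,\delta_0\}$ so that Lemma~\ref{L:tower} applies to
all $d<\delta$, all $h\in\HH$, and all $\lambda=\ell(\cdot\,|\,\KK_i)$ with
$\ell(\KK_i)>0$.

Given the current pair $(u,u')$, we sample the pairs $(\eta^y,\eta'^y)$
independently. If $0<d_y<\delta$, we choose $i$ with probability $\ell(\KK_i)$
and use the lemma with $d=d_y$ and $h=h_{y,i}$. Otherwise we take
$\eta'^y=\eta^y$. Both noises have law $\ell^{\otimes Y}$, and
$\|\eta^z-\eta'^z\|_E\le C_1Md_z$ for all $z$.

Iterate this construction, and denote by $\FF_k$ the resulting filtration. Put
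\[
D_y(k)=\min\{1,(d_y(k)/\delta)^s\},\qquad
\widetilde D_y(k)=\begin{cases}qD_y(k)&\text{if }d_y(k)<\delta,\\
1&\text{otherwise.}\end{cases}
\]
Conditions (i), (ii) and the subadditivity of $t^s$ give
\begin{equation}\label{super}
\E\bigl(D_y(k+1)\,|\,\FF_k\bigr)\le\widetilde D_y(k)
+C_2\sum_{z\ne y}a_{yz}^sD_z(k),
\end{equation}
where $C_2$ depends only on $C,C_1,M,\delta,s$. Since
$\widetilde D_y\le D_y$, the numbers $V_k=\sup_y\E D_y(k)$ satisfy
$V_{k+1}\le(1+C_2\alpha)V_k$.

\smallskip
{\it Step 2: Contraction.} We allow the initial pair to be random. Fix $y$, and
let $\sigma$ be the first $k\in[0,m]$ with $d_y(k)<\delta$, or $\sigma=m$ if
there is none. By \eqref{super} and optional stopping,
\[
\E D_y(m+1)\le\E\widetilde D_y(\sigma)+C_2\alpha\sum_{k=0}^mV_k.
\]
If $d_y(0)<\delta$, then $\widetilde D_y(\sigma)=qD_y(0)$. Otherwise
$D_y(0)=1$. The event $\{\|\eta_k^y\|_E\le r,\ 1\le k\le m\}$ is independent
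of $\FF_0$ and has a probability $p>0$, because $0\in\KK$. On this event
$d_y(\sigma)<\delta$. Indeed, if $d_y(k)\ge\delta$ for all $k<m$, then
$\eta_k'^y=\eta_k^y$ for $k\le m$, so (iii$_\delta$) applies to both
trajectories. It follows that
\[
V_{m+1}\le\bigl(1-p(1-q)+C_2\alpha(m+1)(1+C_2\alpha)^m\bigr)V_0.
\]
The factor is less than one for small $\alpha$. We iterate and use
$\min\{1,d_y\}\le D_y$.
\end{proof}

\section{Proof of the Main Theorem}

In each setting, we find an invariant set $\BB$ to which Theorem~\ref{T:abs}
applies, which carries a stationary measure $\mu$, and which absorbs each ball
$\{\|u\|\le R\}$ in a deterministic time. This gives \eqref{mix}. In
particular, $\PPPP_k^*\delta_u\to\mu$ for every $u\in X$, and uniqueness
follows by dominated convergence.

\subsection{Poincar\'e domains}

In setting (A), there is one norm and $I_0=0$. We use the following results of
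\cite[Section~2]{Ner22}, whose proofs require only that $\KK$ be compact.
\begin{itemize}
\item The map $S:H\times E\to H$ is $C^2$, with derivatives bounded on bounded
sets. For some $\varkappa_0<1$, we have
$\|S(u,\eta)\|^2\le\varkappa_0^2\|u\|^2+C\|\eta\|_E^2$.
\item At each point of $H\times\KK$, the operator $D_uS$ is the sum of a
compact operator and an operator of norm at most $\varkappa_0$, and $D_\eta S$
has dense image.
\item Given trajectories $u^n$ with bounded initial states and forces in
$\KK$, and integers $k_n\to\infty$, the sequence $u^n_{k_n}$ is precompact.
\end{itemize}
Hence there is an absorbing ball, and its $\omega$-limit set $\aA$ is compact,
satisfies $S(\aA\times\KK)\subset\aA$, and attracts bounded sets uniformly in
the forces. It carries a stationary measure by the Bogolyubov--Krylov
argument. Let $\BB$ be the set of points all of whose trajectories stay within
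distance $r_0$ of $\aA$. This set is closed, invariant and absorbing.
Conditions (i) and (iii$_\delta$), for every $\delta$, follow from the first
property.

Let $\e=(1-\varkappa_0)/4$. By the second property, the density of $F$ and the
compactness of $\aA\times\KK$, there is a finite set $\HH\subset F$ such that
\[
\min_{h\in\HH}\|D_uS(u,\xi)w+D_\eta S(u,\xi)h\|\le\varkappa_0+\e
\quad\text{for }(u,\xi)\in\aA\times\KK,\ \|w\|=1.
\]
If $r_0$ is small, the bound $\varkappa_0+2\e$ holds for all $u\in\BB$.
Partition $\KK$ into sets $\KK_i$ of small diameter and fix $\xi_i\in\KK_i$.
Let $h_{0,i}$ be the first element of $\HH$ that achieves this bound for
$\xi=\xi_i$ and $w=(u'-u)/d_0$. For small $\delta_0$, Taylor's formula gives
(ii) with $\varkappa=\varkappa_0+3\e$. This proves case (A).

\subsection{Preliminaries on the damped plane}

From now on, $D=\R^2$ and $a>0$. Put $A=-\nu\Delta+a$. For a matrix field
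$\sigma$, put $\DD\sigma=\Pi\diver\sigma$, where $\Pi$ is the Leray
projection. If $\sigma$ is smooth and compactly supported, then $\DD\sigma$
and its derivatives are $O(\lag x\rag^{-3})$. Cutting off the stream function
then shows that $\DD\sigma\in E^\gamma$.

The operator $e^{-tA}\DD$ is the convolution with a kernel bounded by
$C(\sqrt t+|x|)^{-3}$. Solutions are understood in the mild sense
(cf.\ \cite{GMS01}):
\begin{gather*}
u(t)=e^{-tA}u_0-\TT(u\otimes u)(t)+\int_0^te^{-(t-t')A}\eta(t')\dd t',\\
\TT\sigma(t):=\int_0^te^{-(t-t')A}\DD\sigma(t')\dd t'.
\end{gather*}
For $0\le t'\le t\le1$, the usual kernel estimates give
\begin{align}
\|\TT\sigma(t)\|_s&\le C\int_0^t(t-t'')^{-1/2}\|\sigma(t'')\|_s\dd t'',
\label{T1}\\
\|\TT\sigma(t)-\TT\sigma(t')\|_s&\le C(t-t')^{1/2}\|\sigma\|_{s,t}.
\label{T2}
\end{align}
The next result is a version of Zelik's dissipative estimate \cite{Zel13} for
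time-dependent forces. We prove it in the Appendix.

\begin{proposition}\label{P:diss}
Let $\eta$ be divergence-free, with $\sup_t\|\eta(t)\|_1\le M$, and let
$u_0\in X$, $\|u_0\|_0\le R$. There is a unique global solution, and it
satisfies
\[
\|u(t)\|_0\le C(R,M)\ \text{ for }t\ge0,\qquad
\|u(t)\|_{1/2}\le M_1(M)\ \text{ for }t\ge T(R,M).
\]
If $\eta=0$, then $\|u(t)\|_0\to0$ as $t\to\infty$, uniformly for
$\|u_0\|_0\le R$.
\end{proposition}

Let $\theta(x)=(1+|x|/\rho)^{-\gamma}$. Since
$\theta(x-z)\le\theta(x)(1+|z|/\rho)^\gamma$, we can fix $\rho$ so large that
$e^{-A}\theta\le\varkappa_0\theta$ with $\varkappa_0<1$. For $y\in\R^2$, put
\[
N_y(w)=\int\theta(x-y)|w(x)|\dd x.
\]
Then $N_y(e^{-A}w)\le\varkappa_0N_y(w)$. As $2<\gamma<3$, splitting the
convolution at $|z|=(\rho+|x|)/2$ shows that
$(\sqrt t+|\cdot|)^{-3}*\theta\le Ct^{-1/2}\theta$ for $t\le1$. Consider now
the linear problem
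\begin{equation}\label{lin}
\p_tw+Aw+\DD(b\otimes w+w\otimes b)=\DD\sigma+\zeta,\qquad w(0)=w_0,
\end{equation}
with a bounded measurable coefficient $b$. Gronwall's inequality with a weakly
singular kernel gives
\begin{equation}\label{weight}
\sup_{t\le1}N_y(w(t))\le C\Bigl(N_y(w_0)
+\sup_{t\le1}N_y(\sigma(t))+\sup_{t\le1}N_y(\zeta(t))\Bigr),
\end{equation}
where $C$ depends on $b$ only through $\sup|b|$. The same estimate holds in
the sup-norm. The difference of two solutions $u,u'$ of \eqref{NS} satisfies
\eqref{lin} with $b=(u+u')/2$. In particular, $S(\cdot,\eta)$ is Lipschitz in
the metric of $X$ on each ball $\{\|u\|_0\le R\}$.

\subsection{An absorbing set}

We treat (B) and (C) together and assume that $L\ge1$. No constant below
depends on $Y$ or $L$. The forces \eqref{force} with $\eta_k^y\in\KK$ are
uniformly bounded in $C^1$; let $M_1$ be the corresponding constant from
Proposition~\ref{P:diss}. In case (C),
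\begin{equation}\label{tail}
\sup_tN_x(\xi(t,\cdot-z))\le C\lag x-z\rag^{-\gamma}\|\xi\|_E,\qquad\xi\in E.
\end{equation}

Let $\BB_1$ be the set of initial states all of whose trajectories satisfy
$\|u(t)\|_{1/2}\le M_1$ for $t\ge0$. It is invariant and absorbing. Comparison
with the unforced solution by means of \eqref{weight} gives
\begin{equation}\label{forget}
N_x(u(t))\le\beta(t)+C_t\sup_{t'\le t}N_x(\eta(t')),\qquad
u_0\in\BB_1,\ x\in\R^2,
\end{equation}
where $\beta(t)\to0$ as $t\to\infty$.

The last supremum tends to zero as $\dist(x,Y)\to\infty$. This follows from
\eqref{tail} in case (C) and from the compactness of $\KK$ in $E^0$ in case
(B). Also, if $\|u\|_{1/2}\le M_1$ and $N_x(u)$ is small, then $|u(x)|$ is
small. Apply \eqref{forget} with $t\in[m,m+1]$ and $m$ large, starting from
each integer time. We find that for every $\e>0$ there is $R$ such that
\[
\BB=\{u_0\in\BB_1:\ |u(t,x)|\le\e\text{ for all forces, }t\ge0,\
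\dist(x,Y)\ge R\}
\]
is absorbing. The number $\e$ will be fixed below. The set $\BB$ is invariant
and compact in $X$, so it carries a stationary measure.

Estimates \eqref{weight} and \eqref{tail} give (i) with
$a_{yz}=C\lag y-z\rag^{-\gamma}$. Fix $s\in(2/\gamma,1)$. Then
$\alpha\le CL^{-\gamma s}$. Finally, the right-hand side of \eqref{forget}
with $x=y$ and $t=m$ is at most $\beta(m)+C_m'(r+L^{-\gamma})$ if
$\|\eta_k^y\|_E\le r$. Hence, for each $\delta$, condition (iii$_\delta$)
holds for all large $L$, with $m$ and $r$ independent of $L$. In case (B), all
terms involving $L$ are absent. It remains to verify (ii) with data
independent of $L$.

\subsection{Local stabilisation}

After a translation, we may assume that $y=0$. By \eqref{T2}, the trajectories
issued from $\BB_1$ lie in a fixed closed ball $\CC$ of
$C^{1/4}([0,1]\times\R^2)$. This ball is compact in the metric
$\sup_tN_0(b-b')$, which on $\CC$ describes locally uniform convergence.

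\smallskip
{\it Step 1: The compact part.} For $b\in\CC$, let $\widehat w$ solve
\eqref{lin} with the coefficient $b\mathbf 1_{B(R)}$ and $\sigma=\zeta=0$. Put
$\Phi_bw_0=\widehat w(1)-e^{-A}w_0$. By \eqref{weight}, $\Phi_b$ is continuous
in $b$ in the operator norm associated with $N_0$.

We claim that the set $\Sigma=\{\Phi_bw_0:b\in\CC,\ N_0(w_0)\le1\}$ is totally
bounded and lies in the $N_0$-closure of $\VV$. Its elements have the form
$\TT\sigma(1)$, where $\sigma(t)$ is supported in $\overline{B(R)}$ and
bounded in $L^1$. The times $t>1-\tau$ contribute $O(\sqrt\tau)$ in $L^1$. The
remaining part is divergence-free and is bounded, with its gradient, by
$C_\tau\lag x\rag^{-3}$. The claim follows.

\smallskip
{\it Step 2: The controls.} Let $\Lambda_b\zeta=w(1)$, where $w$ solves
\eqref{lin} with $w_0=0$ and $\sigma=0$. By \eqref{weight} and its sup-norm
version, $\Lambda_b$ is bounded from $E$ to the norm $N_0$ and depends
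continuously on $b\in\CC$. Given $w_1\in\VV$ and a smooth $b'$, take
\[
\zeta=w_1+tAw_1+t\DD(b'\otimes w_1+w_1\otimes b')\in E.
\]
Then $\Lambda_b\zeta\to w_1$ as $b'\to b$ uniformly on
$[0,1]\times\supp w_1$. So the closure of $\Lambda_bF$ contains $\Sigma$. By
compactness, there is a finite set $\HH\subset F$ such that
\begin{equation}\label{net}
\min_{h\in\HH}N_0(g+\Lambda_bh)\le\e\qquad\text{for all }g\in\Sigma,\ b\in\CC.
\end{equation}

Partition $\KK$ into sets $\KK_i$ and fix $\xi_i\in\KK_i$. Let $u,u'\in\BB$
and $w_0=u'-u$. Let $b_i$ be the trajectory from $u$ with $\eta^0=\xi_i$ and
all other components equal to zero. We define $h=h_{0,i}$ as the first element
of $\HH$ that achieves the bound \eqref{net} for $b=b_i$ and
$g=\Phi_{b_i}w_0/d_0$.

Now let $\eta,\eta'$ be as in (ii), and let $b$ be the mean of the two
corresponding trajectories. By \eqref{weight} and \eqref{tail},
\[
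\sup_tN_0(b-b_i)\le C\bigl(\diam\KK_i+d_0(1+\|h\|_E)+L^{-\gamma}\bigr).
\]
Hence, if the partition is fine, $\delta_0$ is small and $L$ is large, then
\begin{equation}\label{kill}
N_0(\Phi_bw_0+d_0\Lambda_bh)\le2\e d_0.
\end{equation}

\smallskip
{\it Step 3: The rest of the plane.} Let $w^*$ solve \eqref{lin} with the
coefficient $b$ and $\sigma=\zeta=0$. The difference $w^*-\widehat w$ solves
\eqref{lin} with the coefficient $b\mathbf 1_{B(R)}$, zero initial state, and
\[
\sigma=-\mathbf 1_{\R^2\setminus B(R)}(b\otimes w^*+w^*\otimes b).
\]
Outside the discs $B(z,R)$, $z\in Y$, we have $|b|\le\e$. On $B(z,R)$ we have
$\theta\le C_R\lag z\rag^{-\gamma}\theta(\cdot-z)$. Since
$N_z(w^*(t))\le Cd_z$, estimate \eqref{weight} gives
\[
N_0(w^*(1)-\widehat w(1))\le C_3\e d_0
+C_R'\sum_{z\ne0}\lag z\rag^{-\gamma}d_z,
\]
where $C_3$ does not depend on $\e$ or $R$.

By linearity, $S(u',\eta')-S(u,\eta)$ is the sum of $w^*(1)$, $d_0\Lambda_bh$,
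and the response to the forces $\eta'^z-\eta^z$ with $z\ne0$. The last of
these is estimated by \eqref{weight} and \eqref{tail}. Using \eqref{kill} and
enlarging the constant in $a_{yz}$, we obtain
\[
d_0^+\le(\varkappa_0+2\e+C_3\e)d_0+I_0.
\]
This is (ii), provided that $\e$ was chosen with $(2+C_3)\e<1-\varkappa_0$.
Theorem~\ref{T:abs} now applies for large $L$, and the Main Theorem is proved.

\section{Proof of Theorem~\ref{T:non}}

\subsection{Simulation of a feedback}

Fix $L\ge1$. A \emph{configuration} is an $L$-separated set $\xx\subset\R^2$.
An \emph{$(N,R')$-colouring} is a map $c:\xx\to\{1,\dots,N\}$ such that each
colour class is $R'$-separated.

\begin{proposition}\label{P:sim}
Let $\Psi=\DD\sigma^0$, where $\sigma^0$ is a smooth symmetric matrix field
supported in $B(L/4)$. Let $\varphi^1,\dots,\varphi^J\in\VV$ vanish on
$B(L/2)$, let $\Gamma:\R^J\to\R$ be continuous, and let $\e>0$. There is $R'$
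with the following property. For every $N$, there are smooth
$f_1,\dots,f_N\in E^\gamma$ with compactly supported curl such that
\[
\Bigl\|S\Bigl(u,\sum_{y\in\xx}f_{c(y)}(\cdot-y)\Bigr)-v
-\sum_{y\in\xx}\Gamma\bigl(\lag v,\varphi^1_y\rag,\dots,
\lag v,\varphi^J_y\rag\bigr)\Psi_y\Bigr\|_0\le\e
\]
for every $(N,R')$-coloured configuration and every $u\in X$ with
$\|u\|_0\le1$. Here $v=S(u,0)$.
\end{proposition}

The proof passes through a finite chain of systems of the form
\begin{equation}\label{fb}
\p_tu+Au+\DD(u\otimes u)=\DD(G(t)u)+g(t).
\end{equation}
In each of them, $G(t)$ is a linear operator from vector fields to matrix
fields. Both $G$ and $g$ are smooth in $t$ and bounded in every $C^s$. All
bounds and limits in this subsection are uniform in the configuration and in
the initial state from the unit ball. Each system in the chain will have
bounded solutions on $[0,1]$. By parabolic smoothing, all their derivatives
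are then bounded for $t\ge t_0>0$.

Extend functions by zero to $t<0$, and put
$\MM\sigma(t)=\tau^{-1}\int_{t-\tau}^t\sigma$. Since $\MM$ commutes with
$\TT$, estimate \eqref{T2} implies that
\begin{equation}\label{T3}
\|\TT\sigma-\TT\MM\sigma\|_{s,t}\le C\tau^{1/2}\|\sigma\|_{s,t}.
\end{equation}
We call a function of time \emph{oscillating of size $K$} if it vanishes for
$t\le t_0$ and has the form $\sigma_\tau(t,t/\tau)$, where $\sigma_\tau$ is
$1$-periodic with zero mean in its second argument, and both $\sigma_\tau$ and
its derivative in the first argument are $O(K)$. For such a function with
values in $C^s$, we have $\MM\sigma=O(K\tau)$, and hence
\begin{equation}\label{osc}
\|\TT\sigma\|_{s,1}=O(K\tau^{1/2}).
\end{equation}
The following averaging lemma is proved in the Appendix.

\begin{lemma}\label{L:av}
There is $\e_*=\e_*(\nu,a)>0$ with the following property. Let $u$ be a
bounded solution of \eqref{fb} on $[0,1]$ with $G=G'+G_0$, where $G_0=0$ for
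$t\le t_0$. Let $m(t)$ be an operator, depending on $\tau$, such that one of
the following holds:
\begin{itemize}
\item[\rm(a)] $s=0$, and $m$ is oscillating of size $\tau^{-1/4}$ as an
operator in $C^0$;
\item[\rm(b)] $s=3/2$, and, as an operator in both $C^{1/2}$ and $C^{3/2}$,
$m$ is oscillating of size $\tau^{-1/2}$ and has norm at most
$\e_*\tau^{-1/2}$.
\end{itemize}
Put $w=\TT(mu)$ and $q=mw-G_0u$. Assume that $\|q\|_{s,1}$ is bounded and that
$\|w\|_{s,1}+\|\MM q\|_{s,1}\to0$ as $\tau\to0$. Then, for small $\tau$, the
solution of \eqref{fb} with $G=G'+m$ and the same initial state exists on
$[0,1]$, and it converges uniformly to $u$. The convergence is uniform over
any family for which the hypotheses hold uniformly.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{P:sim}]
By the Weierstrass theorem, we may assume that $\Gamma$ is a polynomial. Call
\eqref{fb} \emph{elementary} if $g$ and $Gu$ are finite sums of terms
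\begin{equation}\label{elem}
h(t)\sum_{y\in\xx}\DD\sigma_y\qquad\text{and}\qquad
h(t)\sum_{y\in\xx}\lag u,\varphi_y\rag\sigma_y,
\end{equation}
respectively. Here $h$ is smooth and vanishes near the ends of the time
interval, $\sigma$ is smooth, symmetric and compactly supported,
$\varphi\in\VV$, and $\supp\varphi\cap\supp\sigma=\varnothing$. In Steps 1 and
2, we approximate the required map by the time-one map of an elementary
system. In Steps 3--6, we remove the feedback while changing that map
arbitrarily little.

\smallskip
{\it Step 1: Fast maps and registers.} Let $X^\infty=X\cap\bigcap_sC^s$. Call
a map of $X^\infty$ \emph{fast} if, on each bounded subset, it is a uniform
limit in every $C^s$ of solution maps of elementary systems over time
intervals whose lengths tend to zero. The maps used below are Lipschitz on
bounded sets of each $C^s$. Therefore their compositions, and their uniform
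limits on bounded sets, are again fast.

Concentrate $h$ in \eqref{elem} on a short interval, keeping $\int h=1$. By
\eqref{T1} and Gronwall's inequality, the viscous and quadratic terms have a
vanishing effect. So the translation by $\sum_y\DD\sigma_y$ is fast, and so is
$e^K$ whenever $K$ is a finite sum of operators
$\sum_y\lag\cdot,\varphi_y\rag\DD\sigma_y$ with $\varphi,\sigma$ as above.

Choose $\zeta=\Delta\zeta^*$, with $\zeta^*\in\VV$ supported in $B(1/2)$, such
that $\int\zeta_1^2\ne\int\zeta_2^2$. A stream function that oscillates
rapidly in one variable gives such a field. Note that
\begin{equation}\label{stress}
\Delta\zeta^*=\DD\bigl(\nabla\zeta^*+(\nabla\zeta^*)^T\bigr).
\end{equation}
Let $\psi=-\DD(\zeta\otimes\zeta)$. Take $\chi\in\VV$, supported in $B(1)$ and
proportional to $(x_1,-x_2)$ on $B(1/2)$, such that
$\lag\psi,\chi\rag=\int(\zeta\otimes\zeta):\nabla\chi=1$. Fix distinct points
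$x^1,\dots,x^{J+2}$ with $|x^j|=L/3$. For small $\varrho>0$, put
\begin{gather*}
\zeta^j=\varrho^{3/4}\zeta\Bigl(\frac{\cdot-x^j}{\varrho}\Bigr),\qquad
\chi^j=\varrho^{-5/2}\chi\Bigl(\frac{\cdot-x^j}{\varrho}\Bigr),\\
\psi^j=-\DD(\zeta^j\otimes\zeta^j)
=\varrho^{1/2}\psi\Bigl(\frac{\cdot-x^j}{\varrho}\Bigr),\qquad \psi^0=\Psi.
\end{gather*}
The \emph{registers} are the functionals $r^j_y(u)=\lag u,\chi^j_y\rag$. The
discs $B(y+x^j,\varrho)$ and $B(y,L/4)$ are pairwise disjoint, and
$\lag\DD\sigma,\chi\rag=-\int\sigma:\nabla\chi$. Hence $r^j_y(\psi^i_z)$
equals one if $(i,z)=(j,y)$ and zero otherwise. For a polynomial $P$ that does
not involve $r^j$, define
\[
\Theta_j(P)u=u+\sum_{y\in\xx}P\bigl(r^1_y(u),\dots,r^{J+2}_y(u)\bigr)\psi^j_y,
\qquad 0\le j\le J+2.
\]
For $j\ge1$, these maps add combinations of the $\psi^j_y$ whose coefficients
are recorded by the registers. Identities between them can therefore be
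checked on the registers.

The maps $\Theta_j(\beta)$ and $\Theta_j(\beta r^i)$, with $\beta\in\R$ and
$i\ne j$, are fast; the second is $e^K$ with $K^2=0$. We claim that
$\Theta_j(\beta(r^i)^2)$ is fast for distinct $i,j\ge1$. Let $\beta>0$ and
$Ku=\sqrt\beta\sum_yr^i_y(u)\zeta^j_y$. Then $K^2=0$, and $I\pm\lambda K$ is
fast by \eqref{stress}. Put $Z=Ku$, and write the unforced solution starting
from $u+\lambda Z$ as $\lambda Z+w(t)$. Then $w(0)=u$ and
\[
\p_tw+Aw+\DD(w\otimes w)=-\lambda AZ-\lambda\DD(Z\otimes w+w\otimes Z)
-\lambda^2\DD(Z\otimes Z).
\]
By \eqref{T1} and Gronwall's inequality, $w$ is bounded in every $C^s$ on
$[0,\lambda^{-2}]$ as $\lambda\to\infty$. Integrating the equation, we get
\[
w(\lambda^{-2})=u-\DD(Z\otimes Z)+O(\lambda^{-1}),\qquad
Kw(\lambda^{-2})=Z+O(\lambda^{-2}).
\]
The second relation holds because $K$ annihilates the right-hand side of the
equation, by disjointness of the supports. Applying $I-\lambda K$ to
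$\lambda Z+w(\lambda^{-2})$ and letting $\lambda\to\infty$, we obtain
$u-\DD(Z\otimes Z)=\Theta_j(\beta(r^i)^2)u$. To change the sign of $\beta$,
conjugate by $(r^i,r^j)\mapsto(-r^i,-r^j)$. This map is fast, being a product
of elementary matrices in $SL_2(\R)$.

\smallskip
{\it Step 2: Computing $\Gamma$.} Consider the polynomials $P(r^1,\dots,r^J)$
such that $\Theta_j(\beta P)$ is fast for $j=J+1,J+2$ and all $\beta$. They
form a vector space containing the affine functions. It is closed under
squaring. Indeed, if $\{i,j\}=\{J+1,J+2\}$, then
\[
\Theta_i(\mp P)\,\Theta_j(\beta(r^i)^2)\,\Theta_i(\pm P)
=\Theta_j(\beta(r^i\pm P)^2),
\]
and $(r^i+P)^2+(r^i-P)^2-2(r^i)^2=2P^2$. So this space contains all
polynomials. Taking $j=J+1$, we see that
\[
\Theta_0(\Gamma)=\Theta_0(-r^j)\,\Theta_j(-\Gamma)\,\Theta_0(r^j)\,
\Theta_j(\Gamma)
\]
is fast.

To load the registers, let
$Kv=\sum_{j=1}^J\sum_y\lag v,\varphi^j_y\rag\psi^j_y$. This operator has norm
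$O(\varrho^{1/2})$ in $C^0$. Thus $e^Kv=v+Kv'$, with
$v'=v+O(\varrho^{1/2})$. Since $\chi$ has zero mean,
$r^j_y(v)=O(\varrho^{1/2}\|v\|_1)$. For $v$ in a bounded subset of $X^\infty$,
it follows that
\[
e^Kv=v+O(\varrho^{1/2}),\qquad
r^j_y(e^Kv)=\lag v,\varphi^j_y\rag+O(\varrho^{1/2}),\quad 1\le j\le J.
\]
For small $\varrho$, the map $u\mapsto\Theta_0(\Gamma)e^KS(u,0)$ is therefore
close to the required one in $C^0$. Unforced solutions are bounded in
$X^\infty$ for $t\in[1/2,1]$. So free evolution, followed just before time one
by an approximation of the fast map $\Theta_0(\Gamma)e^K$, gives the
elementary system we need. It does not involve the colouring.

\smallskip
{\it Step 3: Reduction to commutators.} Identify vectors with complex numbers.
Since $\DD$ annihilates scalar matrices, we may also identify a symmetric
matrix $\sigma$ with $(\sigma_{11}-\sigma_{22})/2+i\sigma_{12}$. From
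$\DD\sigma=\diver\sigma-\nabla\Delta^{-1}\diver\diver\sigma$ we find that,
outside $\supp\sigma$,
\[
\DD\sigma=\kappa*\bar\sigma,\qquad \kappa(z)=-\frac{2}{\pi\bar z^3}.
\]
Let $b_1,b_2$ be smooth bounded complex functions whose supports are a
positive distance apart. Put $\alpha_1u=b_1\bar u$ and $\alpha_2u=b_2u$. Their
\emph{commutator} is
\[
[b_1,b_2]u:=\alpha_2\DD(\alpha_1u)-\alpha_1\DD(\alpha_2u)
=b_2\,\kappa*(\bar b_1u)-b_1\,\bar\kappa*(b_2u).
\]
Consequently,
\begin{equation}\label{oneway}
[b_1,b_2]u+[ib_1,ib_2]u=2b_2\,\kappa*(\bar b_1u).
\end{equation}

Take $\sigma,\varphi$ from \eqref{elem}. Since $\varphi^\perp$ is the gradient
of a compactly supported function, $\lag u,\varphi\rag=\int\bar\varphi u$ for
$u\in X$. Since $1/\kappa$ is a polynomial,
\[
\sigma(x)\overline{\varphi(x')}
=\sum_{l=0}^32b_{2,l}(x)\,\kappa(x-x')\,\overline{b_{1,l}(x')},
\]
where $b_{1,l}$ and $b_{2,l}$ are smooth and supported in $\supp\varphi$ and
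$\supp\sigma$, respectively.

For a colour $c$, write $b^c=\sum_{c(y)=c}b_y$. Take $R'$ much larger than the
radius of a disc centred at zero that contains all the supports. Apply
\eqref{oneway} to $b^c_{1,l}$ and $b^c_{2,l}$, and sum over $l$ and $c$. We
obtain $\sum_y\lag u,\varphi_y\rag\sigma_y$ plus terms coming from pairs of
distinct points of the same colour. A point $x$ belongs to boundedly many of
the sets $\supp\sigma_y$, and $\sum_{y'}|y-y'|^{-3}\le CR'^{-3}$, where $y'$
runs over the other points of the colour of $y$. So the additional terms have
norm $O(R'^{-3})$ in $C^0$, uniformly in $N$. By \eqref{T1} and Gronwall's
inequality, they change the solutions arbitrarily little if $R'$ is large.

We now fix $R'$ and take any $N$. We have reached a system with $G=\sum_cG^c$,
where $G^c$ is a finite sum of terms $h(t)[b_1^c,b_2^c]$.

Next we separate the colours in time. Let $\omega_1,\dots,\omega_N$ be smooth
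$1$-periodic functions with mean one and disjoint supports. Apply
Lemma~\ref{L:av}(a) with $G_0=0$ and $m=\sum_c(\omega_c(t/\tau)-1)G^c$; its
hypotheses follow from \eqref{osc}. We may thus assume that the $G^c$ have
disjoint compact supports in time. All cut-off functions below are chosen to
preserve this property, and to keep the supports attached to different points
of one colour disjoint.

\smallskip
{\it Step 4: From commutators to multipliers.} Let $h_1(t)$ be a cut-off
function equal to one on $\supp h$. The term $h[b_1^c,b_2^c]$ is the sum of
$j$ copies of $[hb_1^c/\sqrt j,\,h_1b_2^c/\sqrt j]$. We may therefore assume
that each term of $G$ has the form
\[
G_0u=\alpha_2\DD(\alpha_1u)-\alpha_1\DD(\alpha_2u),
\]
where the multipliers $\alpha_i(t,x)$ are so small in $C^{3/2}$ that
\[
m=\sqrt{2\Omega}\,(\alpha_1\cos\Omega t+\alpha_2\sin\Omega t),\qquad
\Omega=2\pi/\tau,
\]
satisfies condition (b) of Lemma~\ref{L:av}. Put
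\[
w_*=\sqrt{2/\Omega}\,\DD(\alpha_1u\sin\Omega t-\alpha_2u\cos\Omega t).
\]
Then $(\p_t+A)w_*=\DD(mu+\sigma)$, where $\sigma$ is oscillating of size
$\tau^{1/2}$ in $C^{3/2}$. By \eqref{osc}, $\TT(mu)=w_*+O(\tau)$. The function
$mw_*-G_0u$ is oscillating of size one. So the lemma allows us to replace
$G_0$ by $m$. We fix a small $\tau$, include $m$ in $G'$, and pass to the next
term. The constant $\e_*$ does not depend on $G'$, so finitely many such
replacements remove all the commutators.

\smallskip
{\it Step 5: From multipliers to travelling waves.} Now $Gu$ is a finite sum
of terms $\alpha^c(t,x)u(x)$, where $\alpha$ is smooth, compactly supported,
and takes values in the real-linear maps of $\C$. For a unit vector $e$, the
matrix $(u\cdot e)\,e^\perp\otimes e^\perp$ corresponds to
$-(eu+e^3\bar u)/4$. The pairs $(e,e^3)$ span $\C^2$ over $\R$, so these maps
span all real-linear maps of $\C$. They change sign when $e$ is replaced by
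$-e$. Also, a real test function $\beta$ equals
$((\beta+\beta_1)^2-(\beta-\beta_1)^2)/4$ if $\beta_1=1$ on its support. It
therefore suffices to treat terms of the form
\[
G_0u=-\frac1{2\nu}\sum_{c(y)=c}b_y^2\,(u\cdot e)\,e^\perp\otimes e^\perp,
\]
where $b(t,x)$ is a real test function.

The summands have disjoint supports, so we compute near a single point $y$ and
omit the sums. For large $k$, put $\tau=2\pi/(\nu k^2)$ and
\begin{gather*}
\vartheta=ke\cdot(x-y)-\nu k^2t,\qquad \phi=k^{-1/2}b_y\sin\vartheta,\\
U=\nabla^\perp\phi=k^{1/2}b_y\cos\vartheta\,e^\perp+O(k^{-1/2}),\qquad
mu=-(U\otimes u+u\otimes U).
\end{gather*}
Condition (a) of Lemma~\ref{L:av} holds. As $\diver u=0$, we have
\[
\diver(mu)=-\nabla^\perp(u\cdot\nabla\phi)-2(U\cdot\nabla)u,\qquad
(U\cdot\nabla)u_i=-\diver(\phi\nabla^\perp u_i).
\]
Let $\phi_*=(2\nu)^{-1}k^{-3/2}b_y(u\cdot e)(\sin\vartheta-\cos\vartheta)$.
Both $(\p_t+A)\phi_*$ and $-u\cdot\nabla\phi$ equal
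$-k^{1/2}b_y(u\cdot e)\cos\vartheta$, up to oscillating terms of size
$k^{-1/2}$. Since $\nabla^\perp$ of a function is the divergence of an
antisymmetric matrix, it follows that
$(\p_t+A)\nabla^\perp\phi_*=\DD(mu+\sigma)$, where $\sigma$ is oscillating of
size $k^{-1/2}$ in $C^0$. By \eqref{osc},
\[
w=\TT(mu)=(2\nu)^{-1}k^{-1/2}b_y(u\cdot e)(\cos\vartheta+\sin\vartheta)e^\perp
+O(k^{-3/2}).
\]
Therefore
\[
mw=(1+\cos2\vartheta+\sin2\vartheta)\,G_0u+O(k^{-1}),
\]
and the lemma allows us to replace $G_0$ by $m$. Again we treat the terms one
at a time.

\smallskip
{\it Step 6: Removing the feedback.} We are left with
$Gu=-(U\otimes u+u\otimes U)$, where $U=\sum_yU_{c(y)}(t,\cdot-y)$. The fields
$U_c$ are smooth, divergence-free and compactly supported in
$(0,1)\times\R^2$, and the summands have disjoint supports in space-time. Also
$g=\sum_yg^*(t,\cdot-y)$, with $g^*$ as in \eqref{elem}. The function $u+U$
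agrees with $u$ at $t=0$ and $t=1$. It solves \eqref{NS} with the force
$\sum_yf_{c(y)}(\cdot-y)$, where
\[
f_c=g^*+\p_tU_c+AU_c+\DD(U_c\otimes U_c).\qedhere
\]
\end{proof}

\subsection{Storing and reading a number}

We shall store one of the \emph{levels} $1/n,2/n,\dots,1$ as the amplitude of
a small pattern. Put $\e=1/(100n)$.

For $\Psi\in\Delta\VV$, let $p_j(z)=\lag e^{-jA}\Psi,\Psi_z\rag$. By
Plancherel's formula, $|p_j(z)|\le p_j(0)$. The ratio
$\sum_{j\ge2}p_j(0)/p_1(0)$ is continuous in $\Psi\in L^2\setminus\{0\}$, and
it is small if $\Psi$ contains only high frequencies. The space $\Delta\VV$ is
dense among the divergence-free $L^2$ fields, because such a field with
harmonic curl is zero. So we can fix $\Psi\in\Delta\VV$ with
\begin{equation}\label{pattern}
p_1(0)=1,\qquad\sum_{j\ge2}p_j(0)\le\e.
\end{equation}
By \eqref{stress}, $\Psi=\DD\sigma^0=\diver\sigma^0$ with $\sigma^0$ symmetric
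and compactly supported. Since $|p_j(z)|\le Ce^{-aj/2}\lag z\rag^{-3}$, we can
fix $L\ge1$ such that $\supp\sigma^0\subset B(L/4)$ and
\begin{equation}\label{far}
\sum_{j\ge1}\ \sup_{\xx,z}\sum_{y\in\xx,\ |y-z|\ge L/2}|p_j(z-y)|\le\e.
\end{equation}
Put $M=(\|\Psi\|_0+1)/(1-e^{-a})$, and choose $\e_1\le1$ with
$\e_1\|\Psi\|_{L^1}\le\e(1-e^{-a})$. The nonlinearity is quadratic, so there
is $\delta\in(0,1/M]$ such that
\begin{equation}\label{almostlin}
\|S(u,0)-e^{-A}u\|_0\le\e_1\delta/2\qquad\text{for }\|u\|_0\le M\delta.
\end{equation}

Let $R>2L$, to be fixed later. Choose a finite set $Z\subset B(2R)$ such that
$\max_{z\in Z}p_1(z-z')\ge1-\e$ for all $z'\in B(2R)$. The \emph{reading} of
$u$ at $x$ is
\[
\mathfrak m(u,x)=\delta^{-1}\max_{z\in Z}\lag S(u,0),\Psi_{x+z}\rag.
\]
Let $\chi_*:\R\to[0,1]$ be continuous and equal to $l$ on $[l-4\e,l+4\e]$ for
every level $l$. Put $d^1=(100,0)$, $d^2=(0,100)$, $d^3=(100,100)$, and
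\[
\mathfrak s(u,y)=\chi_*\Bigl(\operatorname*{median}_{j=1,2,3}\,
\mathfrak m(u,y+Rd^j)\Bigr).
\]
Then $\delta\mathfrak s(u,y)$ is a continuous function of the numbers
$\lag S(u,0),\Psi_{y+Rd^j+z}\rag$, and the fields $\Psi_{Rd^j+z}$ vanish on
$B(L/2)$. Proposition~\ref{P:sim}, with accuracy $\e_1\delta/4$, gives $R'$
and, for every $N$, profiles $f_c$. Once these are fixed,
Proposition~\ref{P:diss} and the sup-norm version of \eqref{weight} give
$\e_0>0$ such that adding $\eta_k'$ changes the time-one map by at most
$\e_1\delta/4$.

Fix a level $l$ and any $(N,R')$-coloured configurations $\xx_0,\xx_1,\dots$
Start from $u_0=\delta l\sum_{y\in\xx_0}\Psi_y$. Put $s_{0,y}=l$ and
$s_{k+1,y}=\mathfrak s(u_k,y)$. By \eqref{almostlin} and induction,
$\|u_k\|_0\le M\delta$ and
\[
\Bigl\|u_{k+1}-e^{-A}u_k-\delta\sum_{y\in\xx_{k+1}}s_{k+1,y}\Psi_y\Bigr\|_0
\le\e_1\delta
\]
for all $k\ge0$. We iterate this relation and use
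\eqref{pattern}--\eqref{almostlin} to get
\[
\Bigl|\delta^{-1}\lag S(u_k,0),\Psi_z\rag
-\sum_{y\in\xx_k,\ |y-z|<L/2}s_{k,y}\,p_1(z-y)\Bigr|\le3\e,\qquad z\in\R^2.
\]
The sum has at most one term. Therefore
\begin{equation}\label{read}
\left.\begin{array}{l}\xx_k\cap B(x,2R)\ne\varnothing,\\[2pt]
s_{k,y}=l\text{ for all }y\in\xx_k\cap B(x,3R)\end{array}\right\}
\ \Longrightarrow\ |\mathfrak m(u_k,x)-l|\le4\e.
\end{equation}

\subsection{Stability of the phases}

We use the following form of Toom's stability theorem for monotone automata
\cite{Too80}; see also the exposition in \cite{Pon13}.

\begin{theorem}[Toom]\label{T:Toom}
Let $Z_1,Z_2,Z_3\subset\Z^2$ be non-empty finite sets whose convex hulls have
no common point. For every $\beta'>0$, there is $\beta>0$ with the following
property. Let $W$ and $\Xi$ be random subsets of $\Z_+\times\Z^2$ such that
\begin{itemize}
\item $W$ contains no point $(0,i)$;
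\item if $(k+1,i)\in W\setminus\Xi$, then $W$ meets each of the three sets
$\{k\}\times(i+Z_j)$;
\item $\IP\{T\subset\Xi\}\le\beta^{|T|}$ for every finite set $T$.
\end{itemize}
Then $\IP\{(k,i)\in W\}\le\beta'$ for all $k$ and $i$.
\end{theorem}

{\it Step 1: The point process.} Take a Poisson process of intensity $L^{-2}$,
and delete every point that has another one within distance $L$. Call the
result $\yy$. Colour its points independently and uniformly with $N$ colours.
Then delete every point that has another point of $\yy$ of the same colour
within distance $R'$. The remaining process $\xx$ is homogeneous, is
$(N,R')$-coloured, and has property 1 of Theorem~\ref{T:non}. Let
$(\yy_k,\xx_k)$, $k\ge0$, be independent copies of $(\yy,\xx)$.

\smallskip
{\it Step 2: Comparison with an automaton.} Put $Q_i=R(i+[0,1)^2)$ and
$\Lambda=\{-3,\dots,3\}^2$. For $x\in Q_i$, we have
\[
Q_i\subset B(x,2R),\qquad B(x,3R)\subset\bigcup_{i'\in i+\Lambda}Q_{i'}.
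\]
Let $(k,i)\in W$ if $s_{k,y}\ne l$ for some $y\in\xx_k\cap Q_i$. Let
$(k+1,i)\in\Xi$ if one of the three squares $Q_{i+d^j}$ contains no point of
$\xx_k$. Put $Z_j=\bigcup_{j'\ne j}(d^{j'}+\Lambda)$.

If two of three numbers lie in $[l-4\e,l+4\e]$, then so does their median.
Hence \eqref{read} gives the second hypothesis of Theorem~\ref{T:Toom}. The
first holds by the choice of $u_0$. The sets $Z_1,Z_2,Z_3$ lie in the
half-planes $\{x_2\ge97\}$, $\{x_1\ge97\}$ and $\{x_1+x_2\le106\}$, which have
no common point. Let $\beta\le1/100$ correspond to $\beta'=1/400$. It is an
absolute constant.

A square $Q_i$ can miss $\xx$ for two reasons.
\begin{itemize}
\item It misses $\yy$. This has a probability $\beta_1$ that tends to zero as
$R\to\infty$. These events are independent when $i$ runs over a residue class
modulo $2\Z^2$.
\item A point of $\yy\cap Q_i$ is deleted. This has a probability
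$\beta_2\le C(L,R,R')/N$. These events are independent over a residue class
modulo $m\Z^2$, where $m=m(L,R,R')$.
\end{itemize}
If $T\subset\Xi$, then at least $|T|/6$ points of $T$ share the same index $j$
and the same reason. Summing over these choices and over the subsets of $T$,
we find that
\[
\IP\{T\subset\Xi\}\le
\Bigl(12\max\bigl\{\beta_1^{1/4},\beta_2^{1/m^2}\bigr\}^{1/6}\Bigr)^{|T|}.
\]
We first fix $R$ so that $12\beta_1^{1/24}\le\beta$. This determines $R'$ and
$m$. We then fix $N$ so that $12\beta_2^{1/(6m^2)}\le\beta$, which determines
the $f_c$ and $\e_0$. Theorem~\ref{T:Toom} and \eqref{read} now give
\begin{equation}\label{memory}
\IP\{|\mathfrak m(u_k,0)-l|\le4\e\}\ge1-49\beta'-\beta\ge3/4,\qquad k\ge0.
\end{equation}

\smallskip
{\it Step 3: Stationary measures.} The fields $u_k$ are homogeneous. By
parabolic smoothing, they lie in a fixed ball of $C^{1/2}$, which is compact
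in $X$. On this ball, the maps $S(\cdot,\eta)$, the translations and the
function $\mathfrak m(\cdot,0)$ are continuous. Hence any limit point $\mu_l$
of the Ces\`aro means of the laws of $u_k$ is stationary and
translation-invariant.

The sets $X_l=\{|\mathfrak m(\cdot,0)-l|\le4\e\}$ are pairwise disjoint and
closed in this ball. By \eqref{memory}, $\mu_l(X_l)\ge3/4$. So the matrix
$(\mu_l(X_{l'}))$ is strictly diagonally dominant, and the $n$ measures
$\mu_l$ are linearly independent. This proves Theorem~\ref{T:non}.

\begin{remark}\label{R:lattice}
Colour the lattice $L\Z^2$ by its residue classes modulo $Y=jL\Z^2$, where
$jL\ge R'$, and let $y_c$ be representatives of the classes. Let $\ell$ be the
law of $\sum_c\xi_cf_c(\cdot-y_c)+\zeta$. Here the $\xi_c\in\{0,1\}$ are
independent and vanish with a small positive probability, and $\zeta$ is an
independent, small, $E^\gamma$-valued variable whose law satisfies the
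continuity hypothesis. Then $\ell$ satisfies that hypothesis too. The force
\eqref{force} corresponds to independent thinnings $\xx_k$ of $L\Z^2$, so the
argument above gives $n$ distinct stationary measures. Thus case (C) of the
Main Theorem is false without a lower bound on the separation.
\end{remark}

\section{Appendix}

\subsection{Proof of Proposition~\ref{P:diss}}

By \eqref{T1}, there is a unique local solution, and it continues as long as
$U(t)=\|u(t)\|_0$ stays bounded. A bound for $U$ on a time interval gives a
$C^1$ bound at the end of that interval. For the a priori estimates, we may
assume by approximation that the data are smooth. The maximum principle for
$\omega=\curl u$ gives
\begin{equation}\label{vort}
\|\omega(t)\|_0\le e^{-a(t-t_0)}\|\omega(t_0)\|_0+CM,\qquad t\ge t_0>0.
\end{equation}

Suppose that $U(t_1)\le P$ and $\|\omega(t)\|_0\le W$ for $t\ge t_1$, where
$P,W\ge1$. Put $\varrho=KPW$, with a large constant $K$. Let $\chi$ be a
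smooth function with $\mathbf 1_{B(1)}\le\chi\le\mathbf 1_{B(2)}$, and let
\[
\mathcal E(t)=\sup_x\varrho^{-2}\int\chi\bigl((x'-x)/\varrho\bigr)
|u(t,x')|^2\dd x'.
\]
The difference between $u$ and its average over discs of radius $r$ is the
convolution of $\omega$ with a kernel of $L^1$ norm $Cr$. Hence
\begin{equation}\label{interp}
U\le C\bigl(r\|\omega\|_0+\varrho r^{-1}\mathcal E^{1/2}\bigr),
\qquad 0<r\le\varrho.
\end{equation}

On $B(x,2\varrho)$, write the pressure as $p_1+p_2$, where $p_1$ is generated
by the restriction of $u\otimes u$ to $B(x,4\varrho)$. The $L^2$ bound for the
Riesz transforms and the cubic decay of the kernel of $\nabla p$ give
\[
\|p_1\|_{L^2}\le CU\varrho\,\mathcal E^{1/2},\qquad
|\nabla p_2|\le C\mathcal E/\varrho.
\]
After subtracting a constant, $|p_2|\le C\mathcal E$. The local energy
identity then yields
\[
\mathcal E(t)\le CP^2e^{-2a(t-t_1)}+\int_{t_1}^te^{-2a(t-t')}
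\Bigl[\Bigl(\frac a2+\frac{CU}{\varrho}+\frac C{\varrho^2}\Bigr)\mathcal E
+CM^2\Bigr]\dd t'.
\]
As long as $CU/\varrho+C/\varrho^2\le a/2$, we obtain
\begin{equation}\label{energy}
\mathcal E(t)\le C\bigl(P^2e^{-a(t-t_1)}+M^2\bigr).
\end{equation}
In turn, \eqref{energy} and \eqref{interp} with $r=K^{1/2}P$ give
$U/\varrho\le C(1+M)K^{-1/2}$. Fix $K=K(M)$ large. By continuity,
\eqref{energy} holds for all $t\ge t_1$, so the solution is global and
bounded.

By \eqref{vort}, we may take $W=C(1+M)$ when $t_1$ is large. Then
\eqref{energy} and \eqref{interp} with $r=P^{1/2}$ give $U(t)\le C_MP^{1/2}$
for large $t-t_1$. Finitely many repetitions lead to a bound that depends only
on $M$, and smoothing gives $M_1$. If $\eta=0$, then \eqref{vort} and
\eqref{energy} hold with $M=0$, and \eqref{interp} shows that $U(t)\to0$.

\subsection{Proof of Lemma~\ref{L:av}}

Write the new solution as $u+w+r$, and put $Q(u)=G'u-u\otimes u$. Then $w$ and
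$r$ vanish for $t\le t_0$, and
\[
r=\TT(mr+\sigma),\qquad \sigma=Q(u+w+r)-Q(u)+q.
\]
We work on an interval on which $\|r\|_{s,t}\le1$, so that $\sigma$ is bounded
in $C^s$. Put
\[
J(t)=\int_0^t(t-t')^{-1/2}\|r\|_{s,t'}\dd t'.
\]
This function is non-decreasing. By \eqref{T1}, \eqref{T3} and the hypotheses
on $w$ and $q$,
\[
\|\TT\sigma\|_{s,t}\le o(1)+CJ(t).
\]
If $\tau$ is small in case (a), or $\e_*$ is small in case (b), then
\eqref{T3} gives
\[
\|\TT(mr)-\TT\MM(mr)\|_{s,t}\le\tfrac14\|r\|_{s,t}.
\]
It remains to estimate $\TT\MM(mr)$. We have
\begin{equation}\label{split}
\MM(mr)(t)=(\MM m)(t)\,r(t)
+\frac1\tau\int_{t-\tau}^tm(t')\bigl(r(t')-r(t)\bigr)\dd t',
\end{equation}
and $\MM m=O(\tau^{1/2})$ in both cases.

In case (a), estimate \eqref{T2} bounds the increment of $r$ in \eqref{split}
by $C\tau^{1/2}(\tau^{-1/4}\|r\|_{0,t}+1)$. Hence
$\|\MM(mr)(t)\|_0\le C\|r\|_{0,t}+o(1)$, and
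\[
\|\TT\MM(mr)\|_{0,t}\le o(1)+CJ(t).
\]

In case (b), we use the parabolic Schauder estimates
\[
\|\TT\sigma'\|_{3/2,t}\le C_0\|\sigma'\|_{1/2,t},\qquad
\|\p_t\TT\sigma'\|_{1/2,t}\le C_0\|\sigma'\|_{3/2,t},
\]
where $C_0=C_0(\nu,a)$. They hold because $e^{-tA}\DD$ is bounded on the low
frequencies and has norm at most $C2^je^{-c4^jt}$ on the $j$th dyadic block in
$L^\infty$. The second estimate bounds the increment of $r$ in $C^{1/2}$ by
$C_0\tau(\e_*\tau^{-1/2}\|r\|_{3/2,t}+C)$. The first one and \eqref{split}
then give
\[
\|\TT\MM(mr)\|_{3/2,t}\le C_0^2\e_*^2\|r\|_{3/2,t}+o(1).
\]
We require that $C_0\e_*\le1/2$.

In both cases, we arrive at $\|r\|_{s,t}\le o(1)+CJ(t)$. Gronwall's inequality
gives $\|r\|_{s,t}=o(1)$. For small $\tau$, the bound $\|r\|_{s,t}\le1$
therefore persists up to $t=1$, and the lemma follows.

\begin{thebibliography}{LWXZZ24}

\bibitem[AS05]{AS05} A.~Agrachev and A.~Sarychev. Navier--Stokes equations:
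controllability by means of low modes forcing. {\em J. Math. Fluid Mech.},
7:108--152, 2005.

\bibitem[BC92]{BC92} M.~Ben-Or and R.~Cleve. Computing algebraic formulas
using a constant number of registers. {\em SIAM J. Comput.}, 21:54--58, 1992.

\bibitem[BCK14]{BCK14} Y.~Bakhtin, E.~Cator, and K.~Khanin. Space-time
stationary solutions for the Burgers equation. {\em J. Amer. Math. Soc.},
27:193--238, 2014.

\bibitem[BL19]{BL19} Y.~Bakhtin and L.~Li. Thermodynamic limit for directed
polymers and stationary solutions of the Burgers equation. {\em Comm. Pure
Appl. Math.}, 72:536--619, 2019.

\bibitem[FSS87]{FSS87} U.~Frisch, Z.~S. She, and P.~L. Sulem. Large-scale flow
driven by the anisotropic kinetic alpha effect. {\em Phys. D}, 28:382--392,
1987.

\bibitem[GM00]{GM00} G.~Gielis and R.~S. MacKay. Coupled map lattices with
phase transition. {\em Nonlinearity}, 13:867--888, 2000.

\bibitem[GMS01]{GMS01} Y.~Giga, S.~Matsui, and O.~Sawada. Global existence of
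two-dimensional Navier--Stokes flow with nondecaying initial velocity.
{\em J. Math. Fluid Mech.}, 3:302--315, 2001.

\bibitem[HMS11]{HMS11} M.~Hairer, J.~C. Mattingly, and M.~Scheutzow.
Asymptotic coupling and a general form of Harris' theorem with applications to
stochastic delay equations. {\em Probab. Theory Related Fields},
149:223--259, 2011.

\bibitem[KJ87]{KJ87} J.~Kurzweil and J.~Jarn\'{\i}k. Limit processes in
ordinary differential equations. {\em Z. Angew. Math. Phys.}, 38:241--256,
1987.

\bibitem[KNS20]{KNS20} S.~Kuksin, V.~Nersesyan, and A.~Shirikyan. Exponential
mixing for a class of dissipative PDEs with bounded degenerate noise.
{\em Geom. Funct. Anal.}, 30:126--187, 2020.

\bibitem[KS17]{KS17} S.~Kuksin and A.~Shirikyan. Rigorous results in
space-periodic two-dimensional turbulence. {\em Phys. Fluids}, 29:125106,
2017.

\bibitem[KZ20]{KZ20} S.~Kuksin and H.~Zhang. Exponential mixing for
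dissipative PDEs with bounded non-degenerate noise. {\em Stochastic Process.
Appl.}, 130:4721--4745, 2020.

\bibitem[LLS26]{LLS26} Y.~Liu, Z.~Liu, and Y.~Shi. Non-uniqueness of invariant
measures for the stochastic 2D Navier--Stokes equations. arXiv:2612.36305,
2026.

\bibitem[LWXZZ24]{LWXZZ24} Z.~Liu, D.~Wei, S.~Xiang, Z.~Zhang, and J.-C. Zhao.
Exponential mixing for random nonlinear wave equations: weak dissipation and
localized control. arXiv:2407.15058, 2024.

\bibitem[Ner22]{Ner22} V.~Nersesyan. Ergodicity for the randomly forced
Navier--Stokes system in a two-dimensional unbounded domain. {\em Ann. Henri
Poincar\'e}, 23:2277--2294, 2022. arXiv:1903.00420.

\bibitem[NZ24]{NZ24} V.~Nersesyan and M.~Zhao. Polynomial mixing for the
white-forced Navier--Stokes system in the whole space. arXiv:2410.15727, 2024.

\bibitem[Pon13]{Pon13} L.~Ponselet. Phase transitions in probabilistic
cellular automata. arXiv:1312.3612, 2013.

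\bibitem[Shi21]{Shi21} A.~Shirikyan. Controllability implies mixing II.
Convergence in the dual-Lipschitz metric. {\em J. Eur. Math. Soc.},
23:1381--1422, 2021.

\bibitem[Too80]{Too80} A.~L. Toom. Stable and attractive trajectories in
multicomponent systems. In {\em Multicomponent Random Systems}, pages
549--575. Dekker, New York, 1980.

\bibitem[Vas69]{Vas69} L.~N. Vasershtein. Markov processes over denumerable
products of spaces describing large systems of automata. {\em Problemy
Peredachi Informatsii}, 5(3):64--72, 1969.

\bibitem[Zel13]{Zel13} S.~Zelik. Infinite energy solutions for damped
Navier--Stokes equations in $\R^2$. {\em J. Math. Fluid Mech.}, 15:717--745,
2013.

\bibitem[Zha26]{Zha26} M.~Zhao. Polynomial mixing for infinite-energy
solutions of the white-forced Navier--Stokes equation in an infinite pipe.
arXiv:2610.15216, 2026.

\end{thebibliography}
\end{document}
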